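# Weak solutions of the 3D compressible Navier–Stokes equations: growth 9/8 on every domain, and general pressure laws below the exponent 9/5

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\Omega$ be $\mathbb T^3$, or any domain in $\mathbb R^3$ with the no-slip condition. On $(0,T)\times\Omega$, with $T>0$ arbitrary, consider

$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}\mathbb S.$$

Here $\mathbb S=\mu(\nabla u+\nabla u^T)+\xi\operatorname{div}u\,I$, with $\mu>0$ and $2\mu+3\xi\ge0$. Put $\nu=2\mu+\xi$.

Let $\Phi(z)=z^\gamma\log^a(e+z)$, where $\gamma>1$ and $a\ge0$. We always assume:

**(P)** $p$ is locally Lipschitz on $[0,\infty)$, $\int_0^1|p(z)|z^{-2}dz<\infty$, and $c\,\Phi(z)\le p(z)\le C\Phi(z)$ for large $z$.

Set $H(z)=z\int_0^zp(s)s^{-2}ds$. The data satisfy $0\le\rho_0\not\equiv0$, $m_0=0$ on $\{\rho_0=0\}$, and $\rho_0+\Phi(\rho_0)+|m_0|^2/\rho_0\in L^1(\Omega)$.

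On the torus let $V=H^1$ and $\mathbb D=\mathbb T^3$. Otherwise let $V$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla\cdot\|_2$, and let $\mathbb D=\mathbb R^3$. A *solution* means a bounded-energy renormalized weak solution, as in [CMZ]:

1. $\rho\ge0$, $\rho+\Phi(\rho)+\rho|u|^2\in L^\infty_tL^1_x$ and $u\in L^2_tV$. Moreover $\rho\in C_{\rm w}([0,T];L^\gamma)$ and $\rho u\in C_{\rm w}([0,T];L^{2\gamma/(\gamma+1)})$, with initial values $\rho_0$ and $m_0$.
2. The momentum equation holds in $\mathcal D'((0,T)\times\Omega)$.
3. Extend $(\rho,u)$ by zero outside $\Omega$ and by $(\rho_0,0)$ for $t<0$. Then the continuity equation holds on $(-1,T)\times\mathbb D$. For every $b\in C^1[0,\infty)$ that is constant for large $z$, so does
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0.\tag{1}$$
4. For a.e. $t$,
$$\int\big(\tfrac12\rho|u|^2+H(\rho)\big)(t)+\int_0^t\!\!\int\mathbb S:\nabla u\le\int\Big(\frac{|m_0|^2}{2\rho_0}+H(\rho_0)\Big).$$

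### Previous results

For $p=\rho^\gamma$, existence is known in these ranges:

- $\gamma\ge9/5$: Lions [L]. Chaudhuri, Mucha and Zatorska [CMZ] gave a new construction on $\mathbb T^3$.
- $\gamma>3/2$: Feireisl, Novotný and Petzeltová [FNP].
- $\gamma>4/3$ on $\mathbb T^3$: Hong, Peng and Zhu [HPZ]. They state the same range for smooth bounded domains and $\mathbb R^3$ in a remark.
- $\gamma>9/8$ on $\mathbb R^3$: Liu and Zhang [LZ].

For non-monotone pressures, Feireisl [F2] treats $\gamma>3/2$ when $p'\asymp z^{\gamma-1}$ for large $z$. Bresch and Jabin [BJ] need no monotonicity on $\mathbb T^3$, but they require
$$|p'(z)|\le Cz^{\tilde\gamma-1},\qquad \gamma>\tfrac35(\max\{2,\tilde\gamma\}+1)\ge\tfrac95.$$

The exponent $9/5$ in [L], [BJ] and [CMZ] comes from the need for $\rho\in L^2_{t,x}$. Lions' estimate $\rho\in L^{5\gamma/3-1}$ gives this for $\gamma\ge9/5$. The estimate $\rho\in L^q$, $q<\gamma+1/6$, of [HPZ] gives it for $\gamma>11/6$.

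### New results

**Theorem A.** Let $\Omega$ be $\mathbb T^3$ or any domain in $\mathbb R^3$. Assume (P) with either $\gamma>9/8$, or $\gamma=9/8$ and $a\ge7$. Assume also that $p'(z)\ge c>0$ for a.e. large $z$. Then a solution exists.

**Theorem B.** Let $\Omega=\mathbb T^3$, and assume only (P), with $\gamma>12/7$. Then a solution exists, and $\rho\in L^q((0,T)\times\mathbb T^3)$ for every $q<\gamma+2/7$. In particular, $\rho\in L^2_{t,x}$.

Each theorem contains the three-dimensional existence statement of [CMZ]. To my knowledge, the following points are new.

- On the torus and on bounded domains, the threshold drops from $4/3$ to $9/8$. No regularity of the boundary is needed.
- Theorem A goes beyond [LZ] on $\mathbb R^3$ too. It admits $p=\rho^{9/8}\log^7(e+\rho)$, which grows more slowly than every law treated there. It also admits pressures that are non-monotone on a bounded range, for which the threshold was $3/2$.
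- The density is square integrable below Lions' exponent $9/5$.
- The Bresch–Jabin threshold drops from $9/5$ to $12/7$, and their growth condition on $p'$ is removed.

I do not lower the exponent of [LZ] for pure powers: the case $p=\rho^\gamma$ with $1<\gamma\le9/8$ remains open. Also, [HPZ] and [LZ] prove a differential energy inequality, while I use the integrated form of [CMZ].

### Method and credit

Determinant estimates for positive tensors are due to Serre [S]. Liu and Zhang introduced the strategy of bounding the momentum in a negative Sobolev space by a projected determinant estimate. Section 3 is a local estimate of that kind, and it uses the averaging computation of [GLPS]. The weighted bound (7) replaces their covering argument.

Theorem B needs two further steps. One is a second use of the determinant estimate, on the set where the density is large. The other is a doubling argument for the Young measure of the density, inspired by [BJ] and the kinetic formulation in [PS]. The final entropy argument is that of Lions and Feireisl [L, F1]. No result of [HPZ] or [LZ] is assumed.

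## 2. Standard facts and the approximation

**(F1)** Let the pressure be $\delta z^\Gamma+q(z)$, with $\delta>0$, $\Gamma>4$, $q(0)=0$ and $q'\in C_c^\infty(0,\infty)$. Then solutions exist for finite-energy data on smooth bounded domains [F2] and on $\mathbb T^3$ [BJ].

**(F2)** (Commutator lemma of [DL].) Let $u\in L^2_tH^1_{\rm loc}$. Let $v=(v_i)\in L^2_{\rm loc}$ solve $\partial_tv_i+\operatorname{div}(v_iu)=h_i\in L^1_{\rm loc}$. If $\Psi$ is $C^1$ with bounded gradient on a closed convex set containing the range of $v$, then
$$\partial_t\Psi(v)+\operatorname{div}(\Psi(v)u)+(v\cdot\nabla\Psi(v)-\Psi(v))\operatorname{div}u=\nabla\Psi(v)\cdot h.$$

**(F3)** ([L, Lemma 5.1].) Suppose that, locally, $g_n\rightharpoonup g$ in $L^s_{t,x}$ and $h_n\rightharpoonup h$ in $L^{s'}_{t,x}$, with $1<s<\infty$. Suppose $\partial_tg_n$ is bounded in $L^1_tW^{-1,1}_x$, and $\|h_n(t,x+y)-h_n(t,x)\|_{s'}\to0$ as $y\to0$, uniformly in $n$. Then $g_nh_n\to gh$ in $\mathcal D'$.

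**(F4)** (Brenier, McCann; see [V, Theorems 2.12 and 4.8].) Let $f$ be a probability density on $\mathbb R^3$ with finite second moment. There is a convex 1-Lipschitz function $\psi$ whose a.e. defined Hessian satisfies $\det D^2\psi=\frac{4\pi}3f$ a.e. on $\{f>0\}$.

Put $\Gamma=\gamma+a+3$ and $\delta_n=\Phi(n)n^{-\Gamma}$. By cutting off near $0$ and mollifying, choose $q_n$ as in (F1) with
$$\sup_z|q_n(z)-p(\min\{z,n\})|+\int_0^1|q_n-p|z^{-2}dz\le1/n.$$
Let $p_n=q_n+\delta_nz^\Gamma$, with associated potential $H_n$. Then $p_n\to p$ and $H_n\to H$ locally uniformly.

The function $\Phi_n=\max\{\Phi,\delta_nz^\Gamma\}$ equals $\Phi$ on $[0,n]$ and satisfies $\gamma\le z\Phi_n'/\Phi_n\le\Gamma$. Hence, uniformly in $n$,
$$c\Phi_n-C\le p_n\le C\Phi_n+C,\qquad c\Phi_n-Cz\le H_n\le C(\Phi_n+z).$$

Let $\Omega_n$ be smooth bounded domains exhausting $\Omega$, with $\Omega_n=\mathbb T^3$ in the periodic case. Let $(\rho_n,u_n)$ be a solution on $\Omega_n$ with pressure $p_n$ and data
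$$\rho_{0n}=1_{\Omega_n}\min\{\rho_0,n\},\qquad m_{0n}=m_0\rho_{0n}/\rho_0.$$
The initial energies converge by dominated convergence. Conservation of mass and the energy inequality give
$$\|\rho_n+\rho_n|u_n|^2+\Phi_n(\rho_n)\|_{L^\infty L^1}+\|u_n\|_{L^2V}\le C.\tag{2}$$
On the torus this uses Poincaré's inequality. Indeed, the mass and $L^\gamma$ bounds force $\rho_n(t)\ge c$ on a set of measure at least $c$, and $u_n(t)$ is bounded in $L^2$ on that set.

## 3. A local determinant estimate

In Sections 3–5 we drop the index $n$, and all constants are independent of $n$. Fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, and take $n$ large. In the periodic case we lift to $\mathbb R^3$ and take $\chi\in C_c^\infty(\mathbb R^3)$.

Choose $C_0$ so that $P:=p_n(\rho)+C_0\ge c(1+\Phi(\rho))$. In particular $\rho\le CP$. The localized momentum $M=\chi\rho u$ satisfies
$$\partial_tM+\operatorname{div}(M\otimes u+\chi PI-\chi\mathbb S)=F,\qquad F=(\rho u\otimes u+PI-\mathbb S)\nabla\chi,\tag{3}$$
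with $\|F\|_{L^1_{t,x}}+\|M\|_{L^\infty L^1}\le C$. For each fixed $n$ we also have $M\in L^2_{t,x}$, since $\Gamma>3$.

Let $\eta=c(1+|x|^2)^{-3}$ have integral one. Write $\eta_r=r^{-3}\eta(\cdot/r)$ and $f^r=\eta_r*f$. Note that $|k|+|\nabla k|\le C\eta$ if $k=\eta$ or $k$ is a Schwartz function. Throughout,
$$r=2^{-j},\qquad L=1+j,\qquad j\ge0.$$

**Lemma 1.** Let $B\in L^1$ be a field of symmetric nonnegative matrices. Suppose $\operatorname{div}B=\operatorname{div}\Sigma+h$, with $\Sigma\in H^{1/2}$ and $h\in L^1$, and that all three are supported in a fixed ball. Then
$$\int(\det B^r)^{1/2}\le C\big(\|h\|_1+L^{1/2}\|\Sigma\|_{\dot H^{1/2}}\big)^{3/2}.$$

*Proof.* Let $f=(\det B^r)^{1/2}$, which is bounded and decays like $|y|^{-9}$. We may assume $I_0=\int f>0$. Take $\psi$ from (F4) for $f/I_0$,, and put $\phi=(\nabla\psi)^r$.

The distributional Hessian of $\psi$ dominates its a.e. Hessian. For nonnegative matrices, $A:A'\ge3(\det A\det A')^{1/3}$. Hence
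$$\int B:\nabla\phi\ge3\int(f^2\det D^2\psi)^{1/3}\ge cI_0^{2/3}.$$

Let $v$ be $\phi$ times a fixed nonnegative cutoff equal to one near the ball. Then $|v|\le C$ and $|\nabla v|\le C/r$. Convexity gives $|\nabla\phi|\le\operatorname{div}\phi$, so integration by parts gives $\|\nabla v\|_1\le C$. Therefore
$$\|v(\cdot+y)-v\|_2^2\le C\min\{1,|y|/r\}\min\{1,|y|\}.$$
Integrating against $|y|^{-4}dy$ yields $\|v\|_{\dot H^{1/2}}^2\le CL$. The lemma now follows from
$$\int B:\nabla\phi=\int\Sigma:\nabla v-\int h\cdot v.\qquad\square$$

For $w\in\mathbb R^3$ define
$$X_wf(y)=\int_0^Tf(t,y+tw)\,dt.$$
If $\tilde f$ is the space-time Fourier transform of $f1_{(0,T)}$, then $\widehat{X_wf}(k)=\tilde f(-w\cdot k,k)$. Also
$$\int_{|w|<1}|k|\,|\tilde f(-w\cdot k,k)|^2dw\le\pi\int_{\mathbb R}|\tilde f(\tau,k)|^2d\tau.$$
Thus $\int_{|w|<1}\|X_wf\|^2_{\dot H^{1/2}}dw\le C\|f\|_2^2$. We can therefore fix $w$ with $|w|<1$, depending on $n$, such that
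$$\|X_w(\chi\mathbb S)\|_{\dot H^{1/2}}\le C.$$

Write $X=X_w$, which commutes with spatial convolution, and set
$$\mathbf P=(\chi P)^r,\qquad\mathbf K=(\chi\rho|u|^2)^r,\qquad\bar P=X\mathbf P,\qquad\bar K=X(\mathbf K+\mathbf P).$$

**Proposition 2.** For all $j\ge0$,
$$\int\bar P\,\bar K^{1/2}dy\le CL^{3/4},\qquad\|\bar P\|_{3/2}\le CL^{1/2}.\tag{4}$$

*Proof.* Let $M_w=\chi\rho(u-w)$ and $A=\rho(u-w)\otimes(u-w)+PI$. By (3) and the continuity equation,
$$(\partial_t+w\cdot\nabla)M_w+\operatorname{div}(\chi A-\chi\mathbb S)=F-(\rho u\cdot\nabla\chi)w.$$
Apply $X$. The endpoint terms $M_w(0,y)$ and $M_w(T,y+Tw)$ are bounded in $L^1$. So Lemma 1 applies to $B=X(\chi A)$ and $\Sigma=X(\chi\mathbb S)$, with $\|h\|_1\le C$.

Now $B^r=\bar PI+B'$, where $B'\ge0$ and $\operatorname{tr}B'=X(\chi\rho|u-w|^2)^r$. Since $\rho|u|^2\le2\rho|u-w|^2+CP$,
$$\det B^r\ge\bar P^2(\bar P+\operatorname{tr}B')\ge c\bar P^2\bar K.$$
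This proves the first bound. The second follows from $\bar P\le\bar K$. $\square$

We will combine (4) with the following consequence of Fubini's theorem:
$$\sup_t|h(t,y+tw)|\le Z(y)\quad\Longrightarrow\quad\iint\mathbf P|h|\,dx\,dt\le\int\bar PZ\,dy.\tag{5}$$

## 4. Regularity of the momentum

Let $S_j$ be the usual smooth frequency cutoff, whose symbol is $1$ for $|k|\le2^j$ and $0$ for $|k|\ge2^{j+1}$. Put $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$. Define
$$\varepsilon_j=(1+j)^{-25/11}\ \text{ in Theorem A},\qquad\varepsilon_j=2^{-3j/8}\ \text{ in Theorem B}.$$

**Proposition 3.** The blocks $M_j=\Delta_jM$ satisfy
$$2^{-j}\|M_j\|_{L^2_{t,x}}\le C\varepsilon_j.\tag{6}$$

*Proof.* Rewrite (3) as
$$(\partial_t+w\cdot\nabla)M=-\operatorname{div}\big(M\otimes(u-w)+\chi PI-\chi\mathbb S\big)+F.$$
Apply $\Delta_j$ and integrate along the lines $x=y+tw$. This gives
$$r|M_j(t,y+tw)|\le C\bar K(y)+CZ(y),\qquad Z=(X|\chi\mathbb S|)^r+r\,(|M(0)|+X|F|)^r.$$
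Since $\|\eta_r\|_{3/2}=C/r$, we have $\|Z\|_{3/2}\le C$. Hence $\int\bar PZ^{1/2}\le\|\bar P\|_{3/2}\|Z\|_{3/2}^{1/2}\le CL^{1/2}$. By (4) and (5),
$$\iint\mathbf P\,|M_j|^{1/2}\le Cr^{-1/2}L^{3/4}.\tag{7}$$

Put $\varrho=(\chi\rho)^r$. By Cauchy–Schwarz and (2),
$$|M_j|^2\le C\varrho\mathbf K,\qquad\|\mathbf K\|_{L^\infty L^1}\le C,\qquad\mathbf K\le Cr^{-3}.\tag{8}$$

*Case A.* Let $\Phi_*(z)=z^{9/8}\log^7(e+z)$, so that $\Phi_*(\rho)\le CP$. For every $s>0$ we have $\rho\le s+s\Phi_*(\rho)/\Phi_*(s)$. Hence $\varrho\le s+Cs\mathbf P/\Phi_*(s)$. Taking $s=\varrho/2$ gives $\Phi_*(\varrho)\le C\mathbf P$.

Fix $\Lambda>0$. By (8), the set $\{\varrho\le\Lambda\}$ contributes at most $C\Lambda$ to $\|M_j\|_2^2$. On $\{\varrho>\Lambda\}$,
$$|M_j|^{3/2}\le Cr^{-9/4}\varrho^{3/4}\le Cr^{-9/4}\Lambda^{-3/8}\log^{-7}(e+\Lambda)\,\mathbf P.$$
So (7) gives
$$\|M_j\|_2^2\le C\Lambda+Cr^{-11/4}L^{3/4}\Lambda^{-3/8}\log^{-7}(e+\Lambda).$$
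Choose $\Lambda=r^{-2}L^{-50/11}$. Then $\log(e+\Lambda)\ge cL$, and both terms are at most $Cr^{-2}L^{-50/11}$.

*Case B.* Now $\rho^{12/7}\le CP$. Let $U=((\chi|u|^6)^r)^{1/6}$, which is bounded in $L^2_tL^6_x$. Hölder's inequality for the measure $\eta_r(x-y)\chi(y)\,dy$, whose mass is at most one, gives
$$|M_j|^2\le C\mathbf P^{7/12}\mathbf K,\qquad|M_j|\le C\mathbf P^{7/12}U.$$
Write $2=\frac{28}{83}+\frac{84}{83}+\frac{54}{83}$ and apply these bounds to the last two factors of $|M_j|^2$. With (8),
$$|M_j|^2\le C(\mathbf P|M_j|^{1/2})^{\frac{56}{83}}\mathbf K^{\frac{42}{83}}U^{\frac{54}{83}}\le Cr^{-\frac{72}{83}}(\mathbf P|M_j|^{1/2})^{\frac{56}{83}}\mathbf K^{\frac{18}{83}}(U^6)^{\frac9{83}}.$$
Use Hölder's inequality in $x$, where $56+18+9=83$, and then in $t$, where $56+27=83$. By (7),
$$\|M_j\|_2^2\le Cr^{-100/83}L^{42/83}.$$
Thus $r\|M_j\|_2\le Cr^{33/83}L^{21/83}\le Cr^{3/8}$. $\square$

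## 5. The effective flux, the pressure and the kinetic energy

In this section we multiply $u$ by a cutoff equal to one near $\operatorname{supp}\chi$, so that $u$ is bounded in $L^2_tH^1(\mathbb R^3)$. Put
$$\omega_J=2^{-J}+\sum_{j\le J}2^{j-J}\varepsilon_j+\sum_{j>J}(j-J+1)\varepsilon_j.$$
In Case A, $\omega_J\to0$ because $25/11>2$. In Case B, $\omega_J\le C2^{-3J/8}$.

**Proposition 4.** Let $f\in L^\infty$ and $g\in L^2$ be supported in $[0,T]\times\operatorname{supp}\chi$, with $\partial_tf+\operatorname{div}(fu)=g$. Then, for $J\ge0$,
$$\Big|\iint\chi\,(P-\nu\operatorname{div}u)(f-S_Jf)\Big|\le C\omega_J\big(\|f\|_\infty+\|g\|_2\big).\tag{9}$$

*Proof.* Normalize so that $\|f\|_\infty+\|g\|_2\le1$. For $k\ge1$ let
$$\phi_k=\nabla\Delta^{-1}\Delta_kf=\alpha_k*f,$$
where $\alpha_k=2^{2k}\alpha(2^k\cdot)$ and $\alpha$ is a Schwartz function. Then $|\phi_k|\le C2^{-k}$. The field $\phi_k$ is smooth in $x$ and $H^1$ in $t$, so we may test (3) with it on $[0,T]$.

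The endpoint terms and the term containing $F$ are $O(2^{-k})$. Since $\nabla\phi_k$ is symmetric,
$$\mathbb S:\nabla\phi_k=\nu\operatorname{div}u\,\Delta_kf+2\mu\operatorname{div}(\phi_k\cdot\nabla u-\phi_k\operatorname{div}u).$$
The last term also contributes $O(2^{-k})$ when integrated against $\chi$. Therefore
$$\iint\chi(P-\nu\operatorname{div}u)\Delta_kf=-\iint M\cdot W_k+O(2^{-k}),$$
where
$$W_k=(\partial_t+u\cdot\nabla)\phi_k=\int(u(x)-u(y))\cdot\nabla\alpha_k(x-y)f(y)\,dy+\alpha_k*g.$$

We have $\|u(\cdot+y)-u\|_2\le|y|\,\|\nabla u\|_2$. By scaling,
$$\|\alpha_k\|_1+\||y|\nabla\alpha_k\|_1\le C2^{-k},\qquad\|\nabla\alpha_k\|_1+\||y|\nabla^2\alpha_k\|_1\le C.$$
Hence $\|W_k\|_{L^2_{t,x}}\le C2^{-k}$ and $\|\nabla W_k\|_{L^2_{t,x}}\le C$. Use the first bound when $j\le k$ and the second when $j>k$. By (6),
$$\Big|\iint M_j\cdot W_k\Big|\le C\varepsilon_j\min\{1,2^{j-k}\}.$$
Summing over $j\ge0$ and $k>J$ gives (9), since $S_kf\to f$ boundedly and a.e. $\square$

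**Proposition 5.** In both cases, $\iint_{\{\rho>\lambda\}}\chi^2P\to0$ as $\lambda\to\infty$, uniformly in $n$. In Case B, for $\lambda\ge2$,
$$\iint_{\{\rho>2\lambda\}}\chi^2P\le C\lambda^{-2/7}(\log\lambda)^{3/4}.\tag{10}$$

*Proof.* Let $b(z)=b_1(z/\lambda)$, where $b_1$ is smooth and nondecreasing, vanishes on $[0,1]$ and equals one on $[2,\infty)$. Take $f=\chi b(\rho)$. By (1), the corresponding $g$ is supported in $\operatorname{supp}\chi$ and satisfies
$$|g|\le C(|u|+|\nabla u|)1_{\{\rho>\lambda\}}.$$
By (9),
$$\iint_{\{\rho>2\lambda\}}\chi^2P\le C\omega_J+C\|f\|_2+\Big|\iint\chi P\,S_Jf\Big|.\tag{11}$$
Here $\|f\|_2\le C\lambda^{-1/2}$ and $\|S_Jf\|_\infty\le C2^{3J}/\lambda$. Letting $\lambda\to\infty$ and then $J\to\infty$ proves the first claim.

In Case B, take $j=J$, so that $r=2^{-J}$. Since $S_{J+1}S_J=S_J$, the last term of (11) is at most $C\iint\mathbf Pf^r$. From $P\ge c\rho^{12/7}$ we obtain
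$$|f(u-w)|\le C\lambda^{-19/14}\chi(\rho|u|^2+P).$$
Mollify the equation $(\partial_t+w\cdot\nabla)f=-\operatorname{div}(f(u-w))+g$ and integrate along lines:
$$f^r(t,y+tw)\le\frac{C\bar K(y)}{r\lambda^{19/14}}+Z(y),\qquad Z=(f(0)+X|g|)^r.$$

At each time, the set $\{\rho>\lambda\}\cap\operatorname{supp}\chi$ has measure at most $C\lambda^{-12/7}$. Hence $\|Z\|_1+\|f\|_2\le C\lambda^{-6/7}$. Because $f^r\le1$, we also have
$$f^r(t,y+tw)\le C\big(\bar K/(r\lambda^{19/14})\big)^{1/2}+Z^{1/3}.$$
By (4), (5) and $\int\bar PZ^{1/3}\le\|\bar P\|_{3/2}\|Z\|_1^{1/3}$,
$$\iint\mathbf Pf^r\le CL^{3/4}\big((r\lambda^{19/14})^{-1/2}+\lambda^{-2/7}\big).$$
Choose $r\asymp\lambda^{-11/14}$. Then $r\lambda^{19/14}\asymp\lambda^{4/7}$ and $\omega_J\le C\lambda^{-33/112}\le C\lambda^{-2/7}$. Now (11) gives (10). $\square$

In Case B, take $\chi=1$ on a period cell. Since $P\ge c\rho^\gamma$, (10) implies
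$$\sup_n\|\rho_n\|_{L^q((0,T)\times\mathbb T^3)}<\infty\qquad\text{for all }q<\gamma+2/7.\tag{12}$$

Finally, let $u^{[N]}=(1-N/|u|)_+u$. Then $|\nabla u^{[N]}|\le C|\nabla u|$ and $\|u^{[N]}\|_{L^1_{t,x}}\le C/N$. Splitting $M$ at frequency $2^J$ and using (6) gives
$$\iint\chi\rho|u|\,|u^{[N]}|=\iint M\cdot u^{[N]}\le\frac{C2^{3J}}N+C\sum_{j>J}\varepsilon_j.\tag{13}$$
So the left side tends to zero as $N\to\infty$, uniformly in $n$.

## 6. The weak limit

Extend the approximations to $(-1,T)\times\mathbb D$ as in item 3. By (2) and the equations, along a subsequence,

- $u_n\rightharpoonup u$ in $L^2V$;
- $\rho_n\to\rho$ in $C_{\rm w}([0,T];L^\gamma)$;
- $m_n=\rho_nu_n\to m$ in $C_{\rm w}([0,T];L^{2\gamma/(\gamma+1)})$;
- $\rho_n$ generates a Young measure $\mathsf Y_{t,x}(dz)$.

Write $\langle b\rangle=\int b\,d\mathsf Y$, so that $\langle z\rangle=\rho$. Variance and covariance refer to $\mathsf Y$, and an overline denotes a weak limit.

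By Proposition 5, $p_n(\rho_n)$ is locally equi-integrable. Hence $p_n(\rho_n)b(\rho_n)\rightharpoonup\langle pb\rangle$ in $L^1_{\rm loc}((0,T)\times\Omega)$ for every bounded continuous $b$.

**The convective term.** For fixed $N$, the field $u_n-u_n^{[N]}$ is bounded in $L^\infty\cap L^2H^1_{\rm loc}$. Let $v_N$ be its weak limit. Then $v_N\to u$ in $L^1_{\rm loc}$ as $N\to\infty$. By (F3),
$$m_n\otimes(u_n-u_n^{[N]})\to m\otimes v_N\quad\text{in }\mathcal D'.$$
By (13), $m\otimes v_N$ is Cauchy in $L^1_{\rm loc}$, and its limit must be $m\otimes u$. Using (13) again, $m_n\otimes u_n\to m\otimes u$ in $\mathcal D'$.

The same argument, with $\|\rho_nu_n^{[N]}\|_1\le C/N$, shows that $m=\rho u$. Thus $(\rho,u)$ satisfies the continuity equation, and the momentum equation with pressure $\langle p\rangle$. Mass is conserved, since $m\in L^\infty L^1$.

For $b$ as in (1), (F3) also gives
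$$\partial_t\langle b\rangle+\operatorname{div}(\langle b\rangle u)=\overline{(b(\rho)-\rho b'(\rho))\operatorname{div}u}.\tag{14}$$

**The effective flux.** Let $\varphi\in C_c^\infty((0,T)\times\Omega)$, and take $\chi=1$ on its spatial support. Apply (9) to $f_n=\varphi b(\rho_n)$. For fixed $J$, the functions $S_Jf_n$ are bounded and equicontinuous in $(t,x)$. So they converge locally uniformly to $S_J(\varphi\langle b\rangle)$. Letting $n\to\infty$ and then $J\to\infty$ gives
$$\overline{b(\rho)\operatorname{div}u}-\langle b\rangle\operatorname{div}u=\nu^{-1}\operatorname{Cov}(p,b)\quad\text{a.e.}\tag{15}$$
Both sides vanish outside $(0,T)\times\Omega$.

## 7. Strong convergence of the density

For $k\ge1$, let $T_k(z)=kT_1(z/k)$. Here $T_1$ is smooth and concave, with $T_1(z)=z$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$. Put
$$\sigma^2=\operatorname{Var}(z),\qquad Q=\langle(\sqrt z-\sqrt\rho)^2\rangle\le2\rho.$$

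**Proposition 6.** In both cases, $\sigma\in L^2((0,T)\times\mathbb D)$, and $\operatorname{Cov}(p,T_k)\ge-CQ$ with $C$ independent of $k$.

*Proof in Case A.* There is $N$ such that, for $z\ge z'$,
$$p(z)-p(z')\ge c(z-z')-C(z\wedge N-z'\wedge N).$$
Considering $z\le4N$ and $z>4N$ separately gives
$$(z\wedge N-z'\wedge N)(z-z')\le C_N(\sqrt z-\sqrt{z'})^2.$$
Multiply the first inequality by $T_k(z)-T_k(z')\in[0,z-z']$ and integrate against $\mathsf Y\otimes\mathsf Y$. This yields
$$\operatorname{Cov}(p,T_k)\ge c\operatorname{Var}(T_k)-CQ.$$

On every compact set $E$, (15) gives
$$\int_E\operatorname{Cov}(p,T_k)=\nu\lim_n\int_E(T_k(\rho_n)-\langle T_k\rangle)\operatorname{div}u_n\le C\Big(\int_E\operatorname{Var}(T_k)\Big)^{1/2}.$$
Since $Q\in L^1$, the integral $\int_E\operatorname{Var}(T_k)$ is bounded uniformly in $E$ and $k$. Fatou's lemma gives $\sigma\in L^2$. $\square$

*Proof in Case B.* Since $\gamma+2/7>2$, (12) gives $\langle z^2\rangle\in L^1$. Hence $\rho,\sigma\in L^2$. We will show that $\mathsf Y$ charges at most one positive value.

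**Step 1: the rate of compression.** Define
$$D(t,x,z)=\operatorname{div}u+(p(z)-\langle p\rangle)/\nu.$$
Then (15) reads $\overline{b(\rho)\operatorname{div}u}=\langle bD\rangle$. For finite sums $\Psi=\sum\varphi_i(t,x)b_i(z)$ of smooth compactly supported functions,
$$\Big|\iint\langle\Psi D\rangle\Big|=\lim_n\Big|\iint\Psi(t,x,\rho_n)\operatorname{div}u_n\Big|\le C\Big(\iint\langle\Psi^2\rangle\Big)^{1/2}.$$
By duality $\langle D^2\rangle\in L^1$, and therefore
$$\iint\langle z|D|\rangle<\infty.\tag{16}$$

**Step 2: doubling the density variable.** For $\varphi_1,\varphi_2\in C_c^\infty(\mathbb R)$, put
$$v_i=\langle z\varphi_i(\log z)\rangle,\qquad h_i=-\langle z\varphi_i'(\log z)D\rangle.$$
By (14), $\partial_tv_i+\operatorname{div}(v_iu)=h_i$. Also $|v_i|\le C\rho$.

Apply (F2) to $(\rho,v_1,v_2)$ with $\Psi=v_1v_2/(\rho+\epsilon)$. The coefficient of $\operatorname{div}u$ is $\epsilon v_1v_2/(\rho+\epsilon)^2=O(\epsilon)$. Letting $\epsilon\to0$ and integrating over $\mathbb T^3$ gives
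$$\frac d{dt}\int_{\{\rho>0\}}\frac{v_1v_2}\rho=\int_{\{\rho>0\}}\frac{h_1v_2+v_1h_2}\rho.$$

Introduce the measure
$$d\Pi_t=1_{\{\rho>0\}}\,\frac{zz'}\rho\,\mathsf Y_{t,x}(dz)\,\mathsf Y_{t,x}(dz')\,dx,$$
whose mass is $\int\rho_0$. Write $s=\log z$, $s'=\log z'$ and $D'=D(t,x,z')$. By (16) and the density of sums of tensor products in $C^1_c$,
$$\frac d{dt}\int\Theta\,d\Pi_t=\int(\partial_t-D\,\partial_s-D'\partial_{s'})\Theta\,d\Pi_t\tag{17}$$
in $\mathcal D'(-1,T)$, for every $\Theta(t,s,s')\in C^1$ with compact support in $(s,s')$. For $t<0$, $\Pi_t$ is carried by $\{s=s'\}$.

**Step 3: the measure stays on the diagonal.** Let $\kappa$ be a cutoff equal to one on $[-1,1]$ and supported in $[-2,2]$. Since $p$ is locally Lipschitz,
$$|D-D'|=|p(e^s)-p(e^{s'})|/\nu\le C_N|s-s'|\qquad\text{for }|s|,|s'|\le2N.$$
In (17) take
$$\Theta=\kappa(s/N)\,\kappa(s'/N)\,\frac{Y}{\epsilon+Y},\qquad Y=e^{-2C_Nt}(s-s')^2.$$
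On the support of the cutoffs, $(\partial_t-D\partial_s-D'\partial_{s'})Y\le0$. So only the derivatives of the cutoffs can contribute positively. For a.e. $t$,
$$\int\Theta\,d\Pi_t\le\frac CN\iint\langle z|D|\rangle.$$
The right side does not involve $C_N$. Letting $\epsilon\to0$ and then $N\to\infty$ gives $\Pi_t\{s\ne s'\}=0$.

Hence, a.e. on $\{\rho>0\}$, we have $\mathsf Y=(1-\tau)\delta_0+\tau\delta_{z_*}$ with $\tau z_*=\rho$. Since $p(0)=0$ and $p\ge-C$,
$$\operatorname{Cov}(p,T_k)=\tau(1-\tau)p(z_*)T_k(z_*)\ge-C(1-\tau)\rho\ge-CQ.$$
On $\{\rho=0\}$ we have $\mathsf Y=\delta_0$, and the inequality is trivial. $\square$

### End of the proof of Theorems A and B

**The limit is renormalized.** Let $b$ be as in (1), with $b'=0$ on $[N,\infty)$. Apply (F2), with $\Psi=b$, to equation (14) for $\langle T_k\rangle$. Since $\langle T_k\rangle\to\rho$ a.e., we obtain (1) in the limit $k\to\infty$, provided the source term vanishes.

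Put $t_k=T_k-zT_k'$, so that $0\le t_k\le T_k1_{\{z>k\}}$. The $L^1$ norm of the source is at most
$$C\Big(\iint_{\{\langle T_k\rangle\le N\}}\langle t_k^2\rangle\Big)^{1/2}.$$
On this set, for $k\ge2N$, we have $t_k\le2|T_k-\langle T_k\rangle|$. Hence $\langle t_k^2\rangle\le4\operatorname{Var}(T_k)\le4\sigma^2$. Also $\langle t_k^2\rangle\le\langle z^21_{\{z>k\}}\rangle\to0$ a.e. The source therefore tends to zero by dominated convergence.

**The entropy defect vanishes.** Let $\mathcal L_k(z)=z\int_1^zT_k(s)s^{-2}ds$. This function is convex, equals $z\log z$ on $[0,k]$, and satisfies $z\mathcal L_k'-\mathcal L_k=T_k$.

Write $\mathcal L_k=c_kz+\ell_k$, with $\ell_k$ constant for large $z$. Equations (1) and (14) hold for $\ell_k$, as one sees by using $\ell_k(z+\epsilon)$ and letting $\epsilon\to0$. By (15), the function $\mathcal H_k=\langle\mathcal L_k\rangle-\mathcal L_k(\rho)\ge0$ satisfies
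$$\partial_t\mathcal H_k+\operatorname{div}(\mathcal H_ku)=-\nu^{-1}\operatorname{Cov}(p,T_k)+(T_k(\rho)-\langle T_k\rangle)\operatorname{div}u.$$
It vanishes for $t<0$.

Since $|\ell_k(z)|\le C_kz^{5/6}$, we have $\mathcal H_k\le C_k\rho^{5/6}$, and thus $\mathcal H_ku\in L^1$. So we may integrate over $\mathbb D$, using expanding cutoffs when $\mathbb D=\mathbb R^3$. By Proposition 6, for a.e. $t$,
$$\int\mathcal H_k(t)\le C\int_0^t\!\!\int Q+\|T_k(\rho)-\langle T_k\rangle\|_2\,\|\operatorname{div}u\|_2.$$
The last term tends to zero as $k\to\infty$, because $|T_k(\rho)-\langle T_k\rangle|\le\sigma\in L^2$ and the difference tends to zero a.e.

The inequality $z\log(z/\rho)-z+\rho\ge(\sqrt z-\sqrt\rho)^2$ gives
$$\lim_k\mathcal H_k=\langle z\log z\rangle-\rho\log\rho\ge Q.$$
Fatou's lemma now yields $\int Q(t)\le C\int_0^t\int Q$. Since $Q\in L^\infty L^1$, Grönwall's lemma gives $Q=0$.

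Thus $\mathsf Y=\delta_\rho$. It follows that $\langle p\rangle=p(\rho)$, and that $\rho_n\to\rho$ a.e. along a subsequence. This proves items 1–3.

For item 4, the dissipation is weakly lower semicontinuous, and so is the kinetic energy as a convex functional of $(\rho,m)$. For the internal energy, apply Fatou's lemma to $H_n(\rho_n)+C\rho_n\ge0$ and use convergence of the masses. The integrability claimed in Theorem B follows from (12). $\blacksquare$
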